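# Nonlinear resistance exponents for critical planar percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Does a critical percolation cluster built from power-law resistors have a resistance exponent? For site percolation on the triangular lattice and every law $V=I^\alpha$ with $\alpha\ge0$, we prove that the resistance across a box of side $n$ is $n^{\zeta(\alpha)+o(1)}$, and that its moments scale as powers of its mean. The function $\zeta$ is continuous and non-increasing. It starts at the chemical distance exponent and tends to the pivotal exponent $3/4$ without reaching it. This confirms a prediction of Blumenfeld and Aharony from 1985.

## 1 Introduction

In 1982, Kenkel and Straley [14] proposed to study percolation networks whose bonds obey $V=I^\alpha$ instead of Ohm's law. A two-terminal network of such bonds obeys $V=\mathscr R I^\alpha$, and $\mathscr R$ is called its nonlinear resistance.

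Blumenfeld and Aharony [5] observed that on a fixed network $\mathscr R$ tends to the chemical distance as $\alpha\to0$, and to the number of singly connected bonds as $\alpha\to\infty$. They predicted that critical clusters have an exponent $\zeta(\alpha)$ interpolating between the two corresponding dimensions. Series expansions by Meir, Blumenfeld, Aharony and Harris [16] supported this and indicated that the second moment scales as the square of the first. For field-theoretic calculations, see [11, 12].

Rigorous work has concentrated on $\alpha=0$ and $\alpha=1$. Bounds on the planar chemical distance were obtained in [1, 9]. Ambrosio, Miller and Yuan [3] proved tightness for an axiomatic class of approximate metrics on conformal loop ensemble gaskets. In 2026, Đanković, Markering, Miller and Yuan [10] proved that the chemical distance and the linear resistance on the triangular lattice have scaling limits, and deduced that $\zeta(0)$ and $\zeta(1)$ exist. Their deduction uses uniqueness theorems for these two particular continuum metrics.

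On finitely ramified structures an exact recursion is available. Neroli [17] treats $\alpha=0,1$ for percolation on hierarchical lattices, and Cao, Jiao and Qiu [8] homogenise nonlinear energies on nested fractals. For planar percolation, the following questions have, to our knowledge, remained open for every other $\alpha$.

- Is the resistance of the order of its mean, with moments scaling accordingly?
- Does the exponent $\zeta(\alpha)$ exist?
- Does it converge to the chemical and pivotal exponents at the two ends of its range?

We answer all three.

### 1.1 Nonlinear resistor networks

We use oblique coordinates, so the sites of the triangular lattice form $\mathbb Z^2$. Each site is open or closed with probability $1/2$, independently. Distances refer to the supremum norm. Write $B(z,r)$ for a closed ball, $A(z;s,t)=\{x:s\le|x-z|\le t\}$ and $\Lambda_n=[0,n]^2$. We omit $z$ when it is the origin.

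Fix $\alpha\ge0$ and put $q=1+\alpha$. Constants $c,C$ may depend on $\alpha$, but not on the scale.

**Definition 1.1.** Fix a configuration. The *current* of a random simple open path $\gamma$ is the function $I(e)=\operatorname{Prob}(e\in\gamma)$ on edges. Its *energy* is $\sum_eI(e)^q$. The *resistance* $\mathscr R_D(A,B)$ is the least energy of a random open path from $A$ to $B$ inside the set $D$, and is infinite if there is no such path.

An optimal unit flow decomposes into paths, so this is the least power dissipated by a unit current under $V=I^\alpha$. For $\alpha=0$ it is the chemical distance. For $\alpha>0$ it is the power $-\alpha$ of the discrete $p$-modulus with $p=1+1/\alpha$ [2]. It decreases when $D$ grows or sites are opened.

For an annulus $A$, write $\mathscr R(A)$ for the resistance between its two boundaries. Let $\mathscr R_n$ be the left–right resistance of $\Lambda_n$, and let $\mathcal C_n=\{\mathscr R_n<\infty\}$, an event of probability $1/2$.

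**Lemma 1.2.**

1. If a random open path contains, with probability $w$, a path from $A$ to $B$ in $D$, then the edges of $D$ contribute at least $w^q\mathscr R_D(A,B)$ to its energy.
2. The $q$-th root of the energy is convex under mixtures, and subadditive under concatenation followed by loop erasure.
3. If the edges of an open path from $x$ to $y$ are covered by connected open sets $C_1,\dots,C_j\subset D$, then $\mathscr R_D(x,y)\le\sum_i\max_{u,v\in C_i}\mathscr R_D(u,v)$.

*Proof.* For (1), condition on the event and keep only the subpath. Part (2) is Minkowski's inequality. For (3), take a minimal chain of the sets $C_i$ and use that $\mathscr R_D$ satisfies the triangle inequality [13, Theorem 1.8]. ∎

### 1.2 Main results

Sections 2 and 3 show that the resistance has a single order of magnitude.

**Theorem 3.4.** *Let $\alpha\ge0$ and $\bar{\mathscr R}_n=\mathbb E[\mathscr R_n\mid\mathcal C_n]$. For every $k\ge1$, $\mathbb E[\mathscr R_n^k\mid\mathcal C_n]\asymp\bar{\mathscr R}_n^k$. Conditionally on $\mathcal C_n$, the variables $\mathscr R_n/\bar{\mathscr R}_n$ are tight in $(0,\infty)$.*

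Section 4 compares two different meshes and proves the main theorem.

**Theorem 4.2.** *For every $\alpha\ge0$ there is $\zeta(\alpha)$ such that $\bar{\mathscr R}_n=n^{\zeta(\alpha)+o(1)}$. Conditionally on $\mathcal C_n$, $\log\mathscr R_n/\log n\to\zeta(\alpha)$ in probability.*

Section 5 then varies the law.

**Theorem 5.3.** *For $0\le\alpha<\beta$,*
$$0\le\zeta(\alpha)-\zeta(\beta)\le\frac{2(\beta-\alpha)}{1+\beta}.$$
*In particular, $\zeta(\alpha)$ tends to the chemical distance exponent as $\alpha\downarrow0$. Moreover, $\zeta(\alpha)>3/4$ for every $\alpha$, and $\zeta(\alpha)\to3/4$ as $\alpha\to\infty$.*

We neither construct a limiting metric nor compute $\zeta$. From [10] we use only the convergence of clusters in their path metric, which involves no resistance.

The device of closing a recursion for high moments against the growth forced by pivotal points is used on hierarchical lattices in [17, Lemmas 3.1 and A.1]. Here the exact recursion is replaced by an inequality and a local construction. The comparison of meshes in Section 4 follows the coarse-graining of combinatorial moduli, as in [6].

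### 1.3 Percolation inputs

We use Russo–Seymour–Welsh (RSW) estimates, the Harris, BK and Reimer inequalities, and the following facts. See [19] for background.

**(P1) Disjoint paths.** For fixed $\rho>0$, the maximal number of disjoint open paths of diameter at least $\rho n$ in $\Lambda_n$ has exponential tails, uniformly in $n$. This follows from RSW and BK.

**(P2) Arms.** Let $\pi_4(s,t)$ be the probability that four disjoint arms of alternating colours cross $A(s,t)$. Let $\mathcal A_5(s,t)$ be the event that five disjoint arms cross it, with cyclic colours open, closed, open, open, closed. The following hold uniformly for $s$ above a fixed constant, with $o(1)$ referring to $t/s\to\infty$ [19, 21].

- $\pi_4(s,t)=(s/t)^{5/4+o(1)}$, and $\pi_4$ is quasi-multiplicative.
- $\mathbb P(\mathcal A_5(s,t))\asymp(s/t)^2$.
- One arm has probability at most $C(s/t)^c$.
- In a half-plane, $j$ disjoint arms of any colours have probability $(s/t)^{j(j+1)/6+o(1)}$.
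- Two disjoint open arms have probability at most $C(s/t)^b$ for some $b>1/4$ [4]. The exact exponent is found in [20].

If an annulus has no four alternating arms, then by duality all its open crossings are joined inside it.

**(P3) Separation** [15, 19]. Fix disjoint cones in cyclic order, one for each arm. In the four-arm and five-arm events with $t\ge4s$, one may require each arm to stay in its cone within $A(s,2s)$ and $A(t/2,t)$. This costs only a constant factor in probability.

**(P4) Gluing.** Partition the sites into sets $\mathsf F,\mathsf O,\mathsf C$. Call an event *glueable* if, once the colours on $\mathsf F$ are fixed, it is the intersection of an increasing event on $\mathsf O$ and a decreasing event on $\mathsf C$.

Two glueable events that depend on disjoint parts of $\mathsf F$ are positively correlated, and their intersection is glueable. This is Harris' inequality conditionally on $\mathsf F$. Thus RSW paths can be added at constant cost in corridors of macroscopic width, open paths in $\mathsf O$ and closed paths in $\mathsf C$. The events in (P3) are glueable, with the middle annulus in $\mathsf F$ and each cone assigned to its colour.

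**(P5) Convergence of clusters.** Let $X_n$ be the cluster of $\Lambda_n$, of either colour, with the largest Euclidean diameter. The *path metric* between two of its sites is the least diameter of a path joining them in $X_n$. By [10, Theorem 1.1], which builds on [7], the rescaled cluster with its path metric and its planar embedding converges in law in the Gromov–Hausdorff sense.

Consequently, for each $\varepsilon>0$ and all large $n,n'$, there is a coupling in which, with probability at least $9/10$, some map $f:X_{n'}\to X_n$ has these two properties:

- $|f(x)/n-x/n'|\le\varepsilon$ for every $x$;
- if $x,y$ are joined in $X_{n'}$ by a path of diameter at most $\varepsilon n'$, then $f(x),f(y)$ are joined in $X_n$ by a path of diameter at most $3\varepsilon n$.

## 2 Resistance moments

In this section we bound all moments of the resistance diameter of a box by its mean. We first obtain this at certain scales, and then use pivotal points to show that these scales have bounded gaps.

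A *scale* is a power of two that is at least $8$. Fix $a\in(2/3,3/4)$ with $a+b>1$, and an integer $k\ge3$. Note that $ak>2$.

**Definition 2.1.** For a square $Q$ of side $r$, let $Q^+$ be the concentric square of side $3r$. An open cluster of $Q$ is *large* if its diameter is at least $r/4$. Put
$$S(Q)=\sum_{C\text{ large}}\ \max_{x,y\in C}\mathscr R_{Q^+}(x,y),\qquad \mu_r=\mathbb ES(\Lambda_r),\qquad m_r=\|S(\Lambda_r)\|_k .$$
A scale $r$ is *$H$-regular* if $m_s\le H(s/r)^am_r$ for all scales $s\le r$.

Let $\mathcal Q_r$ be the family of squares of side $r$ with corners in $(r/4)\mathbb Z^2$. Every ball of radius $r/4$ lies in one of them.

**Lemma 2.2.** *For every power of two $K\ge2$,*
$$m_{Kr}\le C\big(K^2\mu_r+K^{2/k}m_r\big).\tag{2.1}$$
*For every $H$ there are $K\ge2^{14}$ and $c>0$ such that every $H$-regular $r\ge8K$ satisfies*
$$\mu_{r/K}\ge c\,m_r.\tag{2.2}$$

*Proof.* Let $u$ lie in a large cluster of $\Lambda_{Kr}$. Some $Q\in\mathcal Q_r$ inside $\Lambda_{Kr}$ contains $B(u,r/4)\cap\Lambda_{Kr}$. The cluster of $u$ in $Q$ is large and contains all open edges of $\Lambda_{Kr}$ at $u$. Distinct clusters of $\Lambda_{Kr}$ contain distinct clusters of $Q$. Lemma 1.2(3) therefore gives
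$$S(\Lambda_{Kr})\le\sum_{Q\in\mathcal Q_r,\ Q\subset\Lambda_{Kr}}S(Q).$$
The $O(K^2)$ summands split into $169$ families, each consisting of independent variables. Rosenthal's inequality gives (2.1).

If $r$ is $H$-regular, then $m_r\le CK^2\mu_{r/K}+CHK^{2/k-a}m_r$. For large $K$ the last term is at most $m_r/2$, which proves (2.2). ∎

By (2.2), a large resistance occurs with positive probability at a regular scale. We need it in a form that can be attached to prescribed arms. Fix six disjoint closed cones at the origin, with cyclic colours open, open, closed, open, open, closed. The closed cones point up and down.

**Lemma 2.3.** *For every $H$ there are $c,c_0,r_0>0$ with the following property. For each $H$-regular $r\ge r_0$ there is a glueable event, called a ring, of probability at least $c$, on which*

1. *each cone contains a crossing of $A(r/8,2r)$ of its own colour;*
2. *$\mathscr R(A(r/4,r))\ge c_0m_r$.*

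*The ring depends only on $A(r/8,2r)$. Outside $A(r/4,r)$ it depends only on the cones, which belong to $\mathsf O$ or $\mathsf C$ according to their colour.*

The proof is in Appendix A. Rings placed at pivotal positions add in series.

**Lemma 2.4.** *We have $\mu_n\ge n^{3/4-o(1)}$. Moreover, there is a power of two $L\ge64$ with the following property. If $\mathcal S$ is a set of $H$-regular scales in $[r_0,n/64]$, any two of which differ by a factor of at least $L$, then*
$$\mu_n\ge c(H)\sum_{r\in\mathcal S}(n/r)^2\pi_4(r,n)\,m_r.\tag{2.3}$$

*Proof.* Let $T$ be the left–right resistance of $V=[0,n]\times[-n,2n]$. Every path in $\Lambda_n^+$ between the two vertical sides of $\Lambda_n$ contains a crossing of $V$. Hence $T\le S(\Lambda_n)$ on $\mathcal C_n$.

By (P3), the expected number of sites of $[n/3,2n/3]^2$ through which all crossings of $V$ pass, with $\mathcal C_n$ occurring, is at least $n^{3/4-o(1)}$. Each such site has an incident edge with current at least $1/6$. This proves the first claim.

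For $z\in4r\mathbb Z^2\cap[n/3,2n/3]^2$, place a ring at $z$ and glue on the following paths.

- Extend its closed crossings to the top and bottom of $V$.
- Outside $B(z,3r/2)$, join its two left open crossings to each other and to the left side of $\Lambda_n$. Do the same on the right.
- Extend all four open crossings inwards to an open circuit in $A(z;r/32,r/16)$.

By (P3) and (P4), the resulting event $P(z,r)$ has probability at least $c\pi_4(r,n)$. On it, $\mathcal C_n$ occurs and every crossing of $V$ meets $B(z,r/4)$. So $A(z;r/4,r)$ contributes at least $c_0m_r$ to the energy of any random crossing.

Choose $L$ so that any ball of radius at most $r/L$ meeting $A(z;r/4,r)$ lies in $A(z;r/5,5r/4)$ and meets at most one cone. On $P(z,r)$, some crossing avoids any given such ball, because there are two open lanes on each side.

If $P(z',r')$ also occurs with $r'\le r/L$, then no crossing avoids $B(z',r')$. That ball is therefore disjoint from $A(z;r/4,r)$. Annuli of the same scale are disjoint as well. Thus $T\ge c_0\sum_{r,z}m_r\mathbf 1_{P(z,r)}$, and taking expectations gives (2.3). ∎

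**Theorem 2.5.** *For every $k\ge3$ there is $H$ such that all scales are $H$-regular. For all scales $s\le r$,*
$$\|S(\Lambda_r)\|_k\le C_k\mu_r,\qquad \mu_s\le C(s/r)^a\mu_r,\qquad\mu_{2r}\le C\mu_r.\tag{2.4}$$

*Proof.* By Lemma 2.4, $m_rr^{-a}\to\infty$. Each scale at which this sequence reaches its running maximum is $1$-regular, so such scales are unbounded.

Let $r\ge r_0$ be one of them. Apply (2.3) with $\mathcal S=\{r\}$. Since $a<3/4$, there is a fixed $K_1$ such that $m_{K_1r}>K_1^am_r$. Hence there is another $1$-regular scale in $(r,K_1r]$.

Every large scale $n$ is therefore followed by a $1$-regular scale $r'\le K_1n$. By (2.1), $m_{r'}\le Cm_n$. So $m_s\le(s/r')^am_{r'}\le C(s/n)^am_n$ for $s\le n$. Increasing the constant covers the finitely many remaining scales.

Now (2.2) gives $\mu_r\ge cm_{Kr}\ge c'm_r$. The other two bounds in (2.4) follow from regularity and (2.1). ∎

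From now on we may replace $m_r$ by $\mu_r$ in Lemmas 2.3 and 2.4, and apply them at all large scales. For general $n$, let $\mu_n$ be the value at the largest scale not exceeding $n$.

The next lemma, proved in Appendix C, removes the enlargement of the square.

**Lemma 2.6.** *Let $Y_n$ be the sum of $\max_{x,y\in C}\mathscr R_{\Lambda_n}(x,y)$ over the large clusters $C$ of $\Lambda_n$. Then $\|Y_n\|_k\le C_k\mu_n$ for every $k$.*

## 3 Resistance of annuli

We now show that an annulus has resistance of order at least $\mu_n$ with probability close to one. The sites of an extremal minimum cut are five-arm points, and such points are almost always surrounded by a resistive annulus.

Let $E_r(z)$ be the event $\mathscr R(A(z;r/4,r))\ge c_0\mu_r$. The following estimate is proved in Appendix B.

**Lemma 3.1.** *For every $\eta>0$, if $s$ and $t/s$ are large enough, then*
$$\mathbb P\big(\mathcal A_5(s,t),\text{ and }E_r(0)\text{ fails for all scales }r\in[32s,t/8]\big)\le\eta(s/t)^2 .$$

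**Theorem 3.2.** *For every $\eta>0$ there is $c>0$ such that $\mathbb P(\mathscr R(A(n,2n))<c\mu_n)\le\eta$ for all scales $n$.*

*Proof.* We may assume that $n$ is large. Put $\mathbb A=A(n,2n)$. By (P1), there is $h$ such that, with probability at least $1-\eta/2$, at most $h$ disjoint open paths cross $\mathbb A$. If there is none, the resistance is infinite.

Otherwise, by Menger's theorem, some set of at most $h$ sites meets every open crossing. Call any set meeting all open crossings a *cut*. For a cut $Z$, let $U(Z)$ be the set of sites joined to the outer boundary by open paths in $\mathbb A\setminus Z$. Among the cuts of minimum size, choose $Z$ with $U(Z)$ smallest.

By minimality, each $z\in Z$ lies on a crossing that meets $Z$ only at $z$. This crossing consists of an *inner arm* and an *outer arm*. No open path in $\mathbb A\setminus Z$ joins the inner arm to $U(Z)$.

Put $J=h^2+2h+1$, and choose successively $\rho_0\gg\rho_1\gg\dots\gg\rho_J>0$. We can arrange that, with probability at least $1-\eta/2$, the following hold for all $i<J$.

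1. No open path starting within $4\rho_0n$ of a corner of $\mathbb A$ reaches distance $n/4$ from that corner.
2. There is no boundary site $z$ at distance at least $\rho_0n$ from the corners for which three disjoint arms cross $\mathbb A\cap A(z;3\rho_{i+1}n,\rho_in/2)$.
3. If $z\in\rho_{i+1}n\mathbb Z^2\cap B(3n)$ is the centre of the event $\mathcal A_5(3\rho_{i+1}n,\rho_in/2)$, then $E_r(z)$ holds for some scale $r\in[96\rho_{i+1}n,\rho_in/16]$.

Property 1 uses the one-arm bound. Property 2 fails with probability at most $C\rho_{i+1}^{-1}(\rho_{i+1}/\rho_i)^{3/2}$, by the half-plane bound. By Lemma 3.1, property 3 fails with probability $\rho_i^{-2}o(1)$ as $\rho_{i+1}\to0$.

Consider the distances between points of $Z$, and from points of $Z$ to the two boundaries. There are fewer than $J$ of them, so for some $i$ none lies in $(s,t]:=(\rho_{i+1}n,\rho_in]$. Fix $z\in Z$. By property 1, it is not near a corner.

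Suppose that $z$ is within $s$ of the outer boundary. The half-annulus in property 2, centred at the nearest boundary site, contains no point of $Z$. The inner arm crosses it and cannot be joined within it to the outer boundary. So there is a closed arm on each side, contradicting property 2. The same argument with the outer arm excludes the inner boundary.

Thus $B(z,t)\subset\mathbb A$, and $A'=A(z;s+1,t)$ contains no point of $Z$. We claim that two disjoint paths in $U(Z)$ cross $A'$. If not, Menger's theorem gives a site $w\in U(Z)$ meeting all such crossings. Put
$$Z'=(Z\setminus B(z,s))\cup\{w\}.$$
An open path from the outer boundary that avoids $Z'$ cannot reach $Z$, since it would first have to cross $A'$ within $U(Z)$. Hence $Z'$ is a cut with $|Z'|\le|Z|$ and $U(Z')\subset U(Z)\setminus\{w\}$. This contradicts the choice of $Z$.

The inner arm also crosses $A'$, and is not joined there to either of these two paths. There is therefore a closed arm on each side of it, which gives the five-arm event. By property 3, $z$ is surrounded by an annulus inside $\mathbb A$ with resistance at least $c_0\mu_r$, where $r\ge\rho_Jn$. By (2.4), $\mu_r\ge c\mu_n$.

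Every crossing of $\mathbb A$ visits $Z$, and so crosses one of at most $h$ such annuli. Lemma 1.2(1) gives $\mathscr R(\mathbb A)\ge h^{-q}c_0c\mu_n$. ∎

**Corollary 3.3.** *For every $\eta>0$ there is $c>0$ such that, with probability at least $1-\eta$, every random open path that starts in $\Lambda_n$ and always has diameter at least $n/4$ has energy at least $c\mu_n$.*

*Proof.* For large $n$, take a scale $r\in(n/64,n/32]$ and cover $\Lambda_n$ by boundedly many balls $B(z,r)$. The path crosses one of the annuli $A(z;r,2r)$. Apply Theorem 3.2 and Lemma 1.2(1). ∎

**Theorem 3.4.** *For every $k\ge1$, $\mathbb E[\mathscr R_n^k\mid\mathcal C_n]\asymp\bar{\mathscr R}_n^k\asymp\mu_n^k$. Conditionally on $\mathcal C_n$, the variables $\mathscr R_n/\bar{\mathscr R}_n$ are tight in $(0,\infty)$.*

*Proof.* On $\mathcal C_n$ we have $\mathscr R_n\le Y_n$, so Lemma 2.6 gives the upper bounds. Corollary 3.3 gives the lower bounds. ∎

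## 4 Resistance exponent

We transfer an efficient random path from one mesh to another. The cost is the ratio of the local resistances, up to an arbitrarily small power.

**Lemma 4.1.** *For every $\eta\in(0,1/2)$ there is $C_\eta$ such that, for all sufficiently small dyadic $\varepsilon$ and all scales $n,n'\ge n_0(\varepsilon)$,*
$$\frac{\mu_n}{\mu_{\varepsilon n}}\le C_\eta\,\varepsilon^{-(q+3)\eta}\,\frac{\mu_{n'}}{\mu_{\varepsilon n'}}.$$

*Proof.* Couple two configurations $\omega,\omega'$ as in (P5), and extend them to the whole lattice. Let $z$ range over $\varepsilon\mathbb Z^2\cap[0,1]^2$, and put $Q_z=B(zn,16\varepsilon n)$. With probability at least $9/10$, the following hold for both colours.

1. In $\omega'$, $Y_{n'}\le C\mu_{n'}$.
2. In $\omega'$, each $z$ has a scale $r\in[\varepsilon n',\varepsilon^{1-\eta}n']$ with $\mathscr R(A(zn';r,2r))\ge c_\eta\mu_{\varepsilon n'}$.
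3. In $\omega$, each $Q_z$ has at most $\varepsilon^{-\eta}$ large clusters, and $S(Q_z)\le\varepsilon^{-\eta}\mu_{\varepsilon n}$.
4. In $\omega$, the conclusion of Corollary 3.3 holds.

Property 1 follows from Lemma 2.6. For property 2, every second scale gives about $\frac\eta2\log_2(1/\varepsilon)$ disjoint annuli. Apply Theorem 3.2 to each with failure probability $2^{-10/\eta}$. All of them fail with probability $O(\varepsilon^5)$, which allows a union bound over $z$. Property 3 follows from (P1) and (2.4) with $k>2/\eta$.

Fix configurations for which these properties hold and the map $f$ of (P5) exists. Exchanging colours if necessary, we take $X_n$ and $X_{n'}$ to be open. One colour always crosses a square, so these clusters have diameters at least $n/2$ and $n'/2$.

By property 1, some random path $\gamma'$ in $X_{n'}$ joins two fixed sites at distance at least $n'/2$ and has energy at most $C\mu_{n'}$. Let $w_z$ be the probability that $\gamma'$ meets $B(zn',\varepsilon n')$. On this event it crosses the annulus in property 2. Each edge lies in $O(\varepsilon^{-2\eta})$ of these annuli, so Lemma 1.2(1) gives
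$$\sum_zw_z^q\le C_\eta\,\varepsilon^{-2\eta}\frac{\mu_{n'}}{\mu_{\varepsilon n'}}.\tag{4.1}$$

Cut $\gamma'$ into pieces of diameter at most $\varepsilon n'$, with endpoints $x_0,x_1,\dots$. Choose $z_i$ with $x_i\in B(z_in',\varepsilon n')$. By (P5), $f(x_i)$ and $f(x_{i+1})$ lie in one cluster of $Q_{z_i}$. This cluster is large, because $X_n$ leaves $Q_{z_i}$.

We obtain a chain of pairs $(z,C)$, where $C$ is a large cluster of $Q_z$. Shorten it so that no pair repeats. For each remaining pair, join its entry and exit sites by an optimal random path in $Q_z^+$. Concatenate these paths and erase loops, obtaining a random open path $\gamma$ in $\omega$.

A pair $(z,C)$ is used with probability at most $w_z$. By Lemma 1.2(2), its contribution to the current has $\ell^q$ norm at most $w_zS(Q_z)^{1/q}$. Each edge lies in boundedly many squares $Q_z^+$. By property 3, the energy of $\gamma$ is therefore at most
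$$C\sum_z(\varepsilon^{-\eta}w_z)^q\,\varepsilon^{-\eta}\mu_{\varepsilon n}.$$
The endpoints of $\gamma$ are at distance at least $n/4$, so its energy is at least $c\mu_n$ by property 4. Inserting (4.1) proves the lemma. ∎

**Theorem 4.2.** *For every $\alpha\ge0$ there is $\zeta(\alpha)$ such that $\bar{\mathscr R}_n=n^{\zeta(\alpha)+o(1)}$. Conditionally on $\mathcal C_n$, $\log\mathscr R_n/\log n\to\zeta(\alpha)$ in probability.*

*Proof.* Put $u_j=\log_2\mu_{2^j}$. Its increments are bounded by (2.4). Lemma 4.1 with $\varepsilon=2^{-l}$ gives
$$\limsup_j(u_j-u_{j-l})\le\liminf_j(u_j-u_{j-l})+(q+3)\eta l+\log_2C_\eta .$$
Summing increments along progressions of step $l$,
$$\limsup_j\frac{u_j}j-\liminf_j\frac{u_j}j\le(q+3)\eta+\frac{\log_2C_\eta}{l}.$$
Let $l\to\infty$ and then $\eta\to0$. Thus $u_j/j$ converges, and Theorem 3.4 gives both assertions. ∎

## 5 Dependence on the nonlinearity

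On a fixed graph, only singly connected edges contribute in the limit $\alpha\to\infty$. We show that this limit commutes with the large-scale limit, although for each finite $\alpha$ the other edges change the exponent.

**Lemma 5.1.** *For every $\alpha\ge0$, $\zeta(\alpha)>3/4$.*

*Proof.* Put $v_n=\mu_n/(n^2\pi_4(r_0,n))$. Apply (2.3) to powers of $L$ and use quasi-multiplicativity. For a fixed $i_0$ and all $j>i_0$,
$$v_{L^j}\ge c\sum_{i_0\le i<j}v_{L^i}.$$
The partial sums grow by a factor of at least $1+c$ at each step, so $v_{L^j}\ge c'(1+c)^j$. Since $n^2\pi_4(r_0,n)=n^{3/4+o(1)}$, we get $\zeta(\alpha)\ge3/4+\log(1+c)/\log L$. ∎

**Lemma 5.2.** *We have $\limsup_{\alpha\to\infty}\zeta(\alpha)\le3/4$.*

*Proof.* Fix $\eta>0$ and a large power of two $K$. Put $s_j=(n/16)(8K)^{-j}$ for $0\le j<J$, stopping while $s_j/K$ exceeds a large constant. Thus $J=\log n/\log(8K)-O(1)$.

With probability at least $c$, an open path $\gamma_0$ joins $B(n/2)$ to $\partial B(4n)$. We randomise it one scale at a time, keeping its endpoints.

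At step $j$, split $(s_j/K)\mathbb Z^2$ into $(4K)^2$ cosets of $4s_j\mathbb Z^2$, and choose one uniformly. The balls $B(z,s_j)$ centred in this coset are disjoint. Consider such a ball that contains neither endpoint, and for which $A(z;s_j/K+1,s_j)$ has no four alternating arms.

If the path visits $B(z,s_j/K)$, it crosses this annulus before its first visit and after its last. These two crossings are joined inside the annulus, so we may reroute the path to avoid $B(z,s_j/K)$. Doing this for all such $z$ turns $\gamma_j$ into a path $\gamma_{j+1}$ that lies within distance $2s_j$ of $\gamma_j$.

For $x\in A(n,2n)$, let $z_j(x)$ be a nearest point of $(s_j/K)\mathbb Z^2$. Put $\theta_j(x)=1$ if the annulus at $z_j(x)$ has four alternating arms, and $\theta_j(x)=1-(4K)^{-2}$ otherwise.

Note that $B(x,4s_{j+1})\subset B(z_j(x),s_j/K)$. The path $\gamma_{j+1}$ can meet this ball only if $\gamma_j$ meets $B(x,4s_j)$, and then does so with conditional probability at most $\theta_j(x)$. Hence
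$$\operatorname{Prob}(x\in\gamma_J)\le\prod_{j<J}\theta_j(x).$$

For fixed $x$ the annuli are disjoint, so the $\theta_j(x)$ are independent functions of the configuration. The path $\gamma_J$ crosses $A(n,2n)$. Theorem 3.2 and (P2) now give
$$c\mu_n\le\mathbb E\big[\mathscr R(A(n,2n));\ \gamma_0\text{ exists}\big]\le Cn^2\Big(K^{-5/4+\eta}+e^{-q/(4K)^2}\Big)^J .$$
Therefore
$$\zeta(\alpha)\le2+\frac{\log\big(K^{-5/4+\eta}+e^{-(1+\alpha)/(4K)^2}\big)}{\log(8K)} .$$
Let $\alpha\to\infty$, then $K\to\infty$, and finally $\eta\to0$. ∎

**Theorem 5.3.** *For $0\le\alpha<\beta$, we have $0\le\zeta(\alpha)-\zeta(\beta)\le2(\beta-\alpha)/(1+\beta)$. Moreover, $\zeta(\alpha)>3/4$ for every $\alpha$, and $\zeta(\alpha)\to3/4$ as $\alpha\to\infty$.*

*Proof.* Currents are at most one, so the resistance is non-increasing in $\alpha$. Hölder's inequality over the $O(n^2)$ edges of $\Lambda_n$ gives
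$$\sum_eI(e)^{1+\alpha}\le\Big(\sum_eI(e)^{1+\beta}\Big)^{\frac{1+\alpha}{1+\beta}}(Cn^2)^{\frac{\beta-\alpha}{1+\beta}} .$$
Apply this to the optimal current for $\beta$ and use Theorem 4.2. The remaining claims are Lemmas 5.1 and 5.2. ∎

Thus $\zeta$ maps $[0,\infty)$ continuously onto $(3/4,\zeta(0)]$. Our argument does not exclude intervals on which it is constant.

**Conjecture 5.4.** *The function $\zeta$ is strictly decreasing.*

## Appendix A. Construction of rings

We prove Lemma 2.3 by first confining a large resistance to a two-terminal element. Let $r$ be $H$-regular and large. With $K$ as in (2.2), put $t=r/K$, $m=m_r$ and $\mathscr R=\mathscr R_{\Lambda_t^+}$.

By (2.2), the Paley–Zygmund inequality and (P1), there are $p_0,c_1>0$ such that the following has probability at least $p_0$: some large cluster of $\Lambda_t$ contains sites $x,y$ with $\mathscr R(x,y)\ge c_1m$.

We now choose small dyadic constants one after another, depending only on $H,k,\alpha$. Each choice discards an event, and we keep the total discarded probability below $p_0/2$.

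For dyadic $\rho\le1/2$, let $M(\rho)$ be the maximum of $S(Q)$ over the squares $Q\in\mathcal Q_{\rho t}$ meeting $\Lambda_t$. Regularity gives, for each fixed $\eta>0$,
$$\mathbb P(M(\rho)>\eta m)\le C\rho^{-2}(H\rho^a/\eta)^k,\tag{A.1}$$
which tends to zero with $\rho$. If $u$ lies in a large cluster of $\Lambda_t$, then
$$\mathscr R(u,v)\le M(\rho)\quad\text{whenever an open path joins }u\text{ to }v\text{ inside }B(u,\rho t/4).\tag{A.2}$$

**Step 1: trimming the path.** Choose $\varepsilon$ so that $M(32\varepsilon)\le c_1m/4$ off a discarded event. Divide $\Lambda_t$ into square cells of side $\varepsilon t$, and call the union of their boundaries the *grid*.

Let $\gamma$ be a simple open path from $x$ to $y$ in $\Lambda_t$. Let $x'$ be the first grid site on $\gamma$ at which the initial segment has diameter at least $\varepsilon t$. Define $y'$ symmetrically. The two removed segments lie in $B(x,2\varepsilon t)$ and $B(y,2\varepsilon t)$.

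These sites exist and $x'$ precedes $y'$. Otherwise $\gamma\subset B(x,8\varepsilon t)$, contradicting (A.2). By (A.2) again, $\mathscr R(x',y')\ge c_1m/2$. Every site of $\gamma$ between $x'$ and $y'$ has two disjoint open arms to distance $\varepsilon t/2$.

**Step 2: selecting a cell.** Split this part of $\gamma$ into excursions between consecutive visits to the grid. Each excursion lies in one closed cell.

An excursion of diameter at most $\delta t/4$ lies in a large cluster of some $Q\in\mathcal Q_{\delta t}$ meeting the grid. Outside $Q^+$ there are then two disjoint open arms from distance $2\delta t$ to distance $\varepsilon t/4$ from the centre of $Q$. This event is independent of $S(Q)$. The sum of $S(Q)$ over the squares with these properties therefore has expectation at most
$$C(\varepsilon\delta)^{-1}(\delta/\varepsilon)^b\,H\delta^am .$$
Since $a+b>1$, we can choose $\delta$ so that this sum is at most $c_1m/4$ off a discarded event.

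By (P1), we may also assume that there are at most $N$ longer excursions, for a constant $N$. The triangle inequality, applied as in Lemma 1.2(3), now yields a cell $Q$ and sites $u,v\in\partial Q$ on $\gamma$, joined by an open path in $Q$, with
$$\mathscr R(u,v)\ge c_2m,\qquad c_2=c_1/(4N).$$

**Step 3: wiring the endpoints.** Choose $\rho_1$ so that $M:=M(8\rho_1)\le4^{-q}c_2m$ off a discarded event. Then choose $\rho_1\gg\rho_2\gg\rho_3$ and put $s=\rho_3t$. Off further discarded events:

- no grid site $z$ has four alternating arms across $A(z;\rho_2t,\rho_1t)$ or across $A(z;2s,\rho_2t/4)$;
- no large cluster of $\Lambda_t$ comes within $10s$ of a corner of a cell.

The first is possible because the grid is one-dimensional and the four-arm exponent exceeds one. The second uses the one-arm bound.

If $|u-v|\le\rho_2t$, the long arms from $u$ and $v$ would be joined inside $B(u,\rho_1t)$. Then $\mathscr R(u,v)\le M$ by (A.2), which is false. So $|u-v|>\rho_2t$.

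Choose $z_1,z_2\in\partial Q\cap(s/8)\mathbb Z^2$ within $s/8$ of $u,v$ respectively. Call the balls $D_i=B(z_i,s)$ *doors*.

An open path from $u'\in D_1$ to $D_2$ crosses $A(u;2s,\rho_2t/4)$. So $u'$ is joined to $u$ inside $B(u,\rho_2t/4)$, and $\mathscr R(u,u')\le M$. The same holds at the other end. Lemma 1.2(2) gives
$$\mathscr R(u,v)^{1/q}\le\mathscr R(D_1,D_2)^{1/q}+2M^{1/q},$$
and hence $\mathscr R(D_1,D_2)\ge2^{-q}c_2m$.

**Step 4: the gate.** There are boundedly many possible triples $(Q,z_1,z_2)$, so one deterministic triple occurs with probability at least $c$. Let $W$ be the $s/2$-neighbourhood of $Q$ with the interiors of the doors removed. With probability at least $c$:

- **(G1)** an open path in $Q$ joins $B(z_1,s/8)$ to $B(z_2,s/8)$;
- **(G2)** $\mathscr R_W(\partial D_1,\partial D_2)\ge2^{-q}c_2m$.

Assign $Q\cap W$ to $\mathsf F$, the interiors of the doors to $\mathsf O$, and $W\setminus Q$ to $\mathsf C$. Given $\mathsf F$, (G1) is increasing on $\mathsf O$ and (G2) is decreasing on $\mathsf C$. Their intersection is therefore glueable.

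The frame $\{x\in W:\operatorname{dist}(x,Q)\ge s/4\}$ consists of two corridors in $\mathsf C$, each running from one door to the other. By (P4), at constant cost we add:

- **(G3)** a closed path, called a *wall*, from $D_1$ to $D_2$ in each corridor;
- **(G4)** an open circuit in each $A(z_i;s/8+1,s/4)$.

Call the resulting event a *gate*. The walls and doors enclose a *chamber* contained in $W$.

An open path can be attached to each circuit in (G4) through a straight corridor that leaves the door away from $Q$ and avoids $W$. A closed path can be attached to each wall by crossing the frame transversally. These four attachments alternate in colour around the gate.

**Step 5: the ring.** Place a translate of the gate in each of the four open cones, at distance $r/2$ from the origin. The gates have diameter at most $r/1000$, so they fit if the cones have a fixed moderate width.

Within each open cone, join one door to $\partial B(r/8)$ and the other to $\partial B(2r)$ by open paths. Join walls of consecutive gates by closed paths running around $A(r/4,r)$. Add a closed radial crossing in each closed cone.

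Because the attachments alternate, the open and closed corridors can be chosen disjoint, with widths at least $cr$. By (P4), the resulting event is glueable and has probability at least $c$. It has the crossings and the dependence stated in Lemma 2.3.

The closed connections, walls and doors separate the annulus into an inner region, an outer region and the four chambers. The inner region touches only the inward doors, and the outer region only the outward doors. Hence every open crossing of $A(r/4,r)$ traverses some chamber from one door to the other. By (G2) and Lemma 1.2(1),
$$\mathscr R(A(r/4,r))\ge8^{-q}c_2m .$$
This proves Lemma 2.3. ∎

## Appendix B. The five-arm estimate

We prove Lemma 3.1. Write $\mathcal A=\mathcal A_5(s,t)$ and $E_r=E_r(0)$, and fix $\eta>0$. We first show that, for large $s$, every scale $r\in[32s,t/8]$ and every event $F$ determined outside $B(4r)$,
$$\mathbb P(\mathcal A\cap E_r\cap F)\ge c_\eta\big(\mathbb P(\mathcal A\cap F)-\eta\,\mathbb P(\mathcal A)\big).\tag{B.1}$$
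This is a form of Kesten's separation argument [15].

Mark points on $\partial B(3r)$ with spacing $\delta r$. Let $\mathcal B$ be the event that one of the following holds.

- An arm joins the $2\rho r$-neighbourhood of a corner of $B(3r)$ to distance $r/2$ from that corner.
- For some marked point $z$ at distance at least $\rho r$ from the corners, three disjoint arms cross $A(z;8\delta r,\rho r/2)$, two of them avoiding the interior of $B(3r)$.

By (P2) and Reimer's inequality, $\mathbb P(\mathcal B)\le C\rho^c+C\delta^{-1}(\delta/\rho)^{1+c}$. The event $\mathcal B$ is independent of the five-arm events in $A(s,2r)$ and $A(4r,t)$. We can therefore choose $\rho$ and then $\delta$ so that $\mathbb P(\mathcal A\cap\mathcal B)\le\eta\,\mathbb P(\mathcal A)$.

On $\mathcal A\setminus\mathcal B$, follow the five arms inwards until they first hit $\partial B(3r)$. Let $z_i$ be a marked point within $\delta r$ of the endpoint of the $i$-th truncated arm. No other truncated arm meets $B(z_i,8\delta r)$. Otherwise those two truncated arms, together with the continuation of the $i$-th arm, would cause $\mathcal B$.

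For $\mathbf z=(z_1,\dots,z_5)$, let $G(\mathbf z)$ be the event that there are five disjoint paths of the prescribed colours such that:

- the $i$-th joins $B(z_i,\delta r)$ to $\partial B(t)$ and avoids the interior of $B(3r)$;
- the $i$-th avoids $B(z_l,8\delta r)$ for all $l\ne i$.

We consider only tuples in the correct cyclic order, with points at least $7\delta r$ apart. By independence,
$$\mathbb P(\mathcal A\cap F\setminus\mathcal B)\le\mathbb P(\mathcal A_5(s,r))\sum_{\mathbf z}\mathbb P(G(\mathbf z)\cap F).\tag{B.2}$$

Assign each ball $B(z_i,3\delta r)$ to $\mathsf O$ or $\mathsf C$ according to the colour of the $i$-th arm. Assign the rest of the exterior of $B(3r)$ to $\mathsf F$. Then $G(\mathbf z)\cap F$ is glueable. Glue it to the following:

- a circuit of the appropriate colour in each $A(z_i;\delta r,2\delta r)$;
- a ring at scale $r$, five of whose crossings are joined to these circuits through disjoint corridors;
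- five arms from $B(s)$ to $\partial B(r/6)$, ending in the same five cones as in (P3), and joined to the ring by paths across these cones.

The result implies $\mathcal A\cap E_r\cap F$. Its probability is at least $c_\delta\,\mathbb P(\mathcal A_5(s,r))\,\mathbb P(G(\mathbf z)\cap F)$. There are $O(\delta^{-5})$ tuples, so (B.2) gives (B.1).

Now take scales $r_1>\dots>r_J$ in $[32s,t/8]$ with successive ratios $32$. Let $F_i$ be the event that $E_{r_1},\dots,E_{r_{i-1}}$ all fail. It is determined outside $B(4r_i)$. The events $E_{r_i}\cap F_i$ are disjoint, and $F_i\supset F_{J+1}$. Summing (B.1) over $i$ gives
$$\mathbb P(\mathcal A\cap F_{J+1})\le\Big(\eta+\frac1{c_\eta J}\Big)\mathbb P(\mathcal A).$$
We may take $J$ arbitrarily large when $t/s$ is large. Since $\mathbb P(\mathcal A)\le C(s/t)^2$ and $\eta$ is arbitrary, Lemma 3.1 follows. ∎

## Appendix C. The boundary estimate

We prove Lemma 2.6. Fix $\theta<1/3$ with $1-\theta<a$. For a scale $s$, mark points with spacing $s$ along each side of $\Lambda_n$. Let $N_s$ count the marked points $z$ for which $B(z,20s)$ is joined in $\Lambda_n$ to distance $n/16$ from $z$. If $20s\ge n/16$, count all marked points.

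The standard moment argument for one-arm counts [18] gives
$$\|N_s\|_k\le C_k(n/s)^{1-\theta}.\tag{C.1}$$
To see this, take $k$ marked points on one side, with consecutive gaps $g_1,\dots,g_{k-1}$, replacing zero gaps by $s$. Sort the gaps, and put $s$ at the start of the list and $n$ at its end.

Between two consecutive values $g<g'$ in this list, the points form groups of diameter at most $kg$, separated by at least $g'$. If all the points are counted, each group has a half-plane arm from radius $40kg$ to radius $g'/40$. These half-annuli, whenever nonempty, are disjoint. By (P2), the probability is at most
$$C_k(s/n)^\theta\prod_{i<k}(s/g_i)^\theta .$$
Summing over the first point and the gaps proves (C.1).

Let $u$ lie in a large cluster of $\Lambda_n$, at distance $d\ge64$ from the boundary. Take the scale $s\in(d/8,d/4]$ and a square $Q\in\mathcal Q_s$ containing $B(u,s/4)$. Then $Q^+\subset\Lambda_n$, and the cluster of $u$ in $Q$ is large.

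At most $CN_s$ squares of side $s$ arise in this way. They belong to a deterministic family $\mathcal W_s$ of $O(n/s)$ squares. The large clusters also have at most $CN_8$ edges within distance $64$ of the boundary, each of resistance at most one. Lemma 1.2(3) gives
$$Y_n\le CN_8+C\sum_{s\le n}N_s\max_{Q\in\mathcal W_s}S(Q).$$

Choose $l\ge2k$ with $1-\theta+1/l<a$. By (2.4), the maximum has $L^l$ norm at most $C(n/s)^{1/l}\mu_s$. Hölder's inequality, (C.1) and (2.4) then give
$$\|Y_n\|_k\le Cn^{1-\theta}+C\mu_n\sum_{s\le n}(n/s)^{1-\theta+1/l-a}.$$
The sum over scales is bounded, and $n^{1-\theta}\le Cn^a\le C'\mu_n$. This proves Lemma 2.6. ∎
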